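# THE STRUCTURE OF CONGRUENCES OF GIVEN ORDER

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that, for every $n$ and $a$, all but finitely many families of congruences of lines of order $a$ in $\mathbf P^n$ are composed with congruences of higher-dimensional varieties, and that the latter can be taken from finitely many families. No smoothness is assumed, and the theorem extends to congruences of subvarieties of any bounded degree. In particular, a congruence of lines of order one has a rational first integral of degree bounded in terms of $n$ alone, and is obtained by iterating fibrations of bounded degree. This extends to every dimension the structure found by Kummer in $\mathbf P^3$.

## Introduction.

A congruence of lines in $\mathbf P^n$ is an irreducible $(n-1)$-dimensional family of lines. Its order is the number of its lines through a general point. The classical problem of the subject is to describe the congruences of a given order.

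Kummer [Ku] solved it for order one in $\mathbf P^3$. Such a congruence either consists of the secants of a twisted cubic, or is obtained by choosing a pencil of lines in each plane of a pencil of planes. The choice can be made with arbitrarily large degree. Thus there are infinitely many families, but all except one are built on the same simple fibration of $\mathbf P^3$.

Orders two and three in $\mathbf P^3$ were studied by Kummer and Fano [F] (see [A]), and Ran [R] treated two-dimensional families of linear spaces of order one. For lines in $\mathbf P^4$, order one was studied case by case by Marletta [M] and De Poi [D1], [D2], [D3]. In arbitrary dimension, the classifications we know require hypotheses on the singularities or on the fundamental locus (see the survey [D-M]). For example, Arrondo, Bertolini and Turrini [A-B-T] classify the smooth congruences whose lines all meet a curve, and propose to study fundamental loci of higher dimension. Peskine [P] studies order one when the fundamental scheme is smooth.

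Here we show that Kummer's dichotomy holds in every dimension and for every positive order, with no such hypotheses. *A congruence whose degree is large compared with its order is composed with a congruence of bounded degree whose members have larger dimension.*

In section 1 we prove that a congruence of lines of order $a$ lies in a complex of degree at most $c(n)a$, however large its own degree is. The main tool is the Hodge index theorem on a surface swept out by a one-parameter family of lines. Every line of the congruence occurring in the family contributes a definite amount to the index inequality, because it has only $n-1$ foci.

In section 2 we prove the main result, Theorem 4. The argument of section 1 can be repeated inside the complex, and then inside smaller and smaller families, as long as their lines connect two general points by a chain. When they no longer do, the chains sweep out the fibration we want. The proof works for subvarieties of any positive dimension and bounded degree, on any projective variety, and the bounds are polynomial in the order.

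In section 3 we deduce a construction of all congruences of order one from finitely many algebraic families and arbitrary rational maps into them. We also show that a quasi-translation of $\mathbf C^n$ has a polynomial invariant of degree bounded in terms of $n$.

Our constants are far from optimal. We do not list the finitely many families, nor decide which of the resulting congruences are smooth.

## §0. Preliminaries and notations.

We work over $\mathbf C$. Degrees in a product of projective spaces are taken in the Segre embedding. We use two standard facts about them. The sum of the degrees of the components of an intersection is at most the product of the degrees (Bézout's inequality, [Fu], Example 12.3.1). Also, projection to a subproduct increases the degree at most by a factor depending on the dimensions, since each multidegree of the image is bounded by a multidegree of the variety.

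Let $V\subset\mathbf P^N$ be an irreducible variety of dimension $n$, and let $0<r<n$. A *congruence* of $r$-folds on $V$ is an irreducible closed $(n-r)$-dimensional subvariety $X$ of a Chow variety of $r$-cycles, whose general member is integral and whose members cover $V$. For lines in $\mathbf P^n$ this is the usual notion, with order zero excluded. We write:

- $d=$ the degree of $V$;
- $e=$ the degree of the members of $X$;
- $a=$ the *order* of $X$, i.e. the number of members through a general point of $V$;
- $R(X)=$ the closure in $V\times V$ of the set of pairs of points lying on the same general member;
- $\omega(X)=\deg R(X)$, the *weight* of $X$.

We say that $X$ is *composed with* a congruence $Y$ on $V$ if the general member of $X$ lies in a member of $Y$. The case $Y=X$ is allowed. A *first integral* of $X$ is a nonconstant rational function on $V$ that is constant on the general member.

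On the universal family $\mathcal U\subset X\times V$, let $H$ and $h$ be the pullbacks of the hyperplane classes of $X$ (in its Chow embedding) and of $V$. Put
$$\mu=H\cdot h^{n-1}>0.$$
The main component of $\mathcal U\times_X\mathcal U$ maps birationally onto $R(X)$, so $ade$ and $\mu$ are two of the bidegrees of $R(X)$. The sequence $H^ih^{n-i}$ is log-concave by the Khovanskii–Teissier inequalities ([L], §1.6). Hence $e\deg X=H^{n-r}h^r\le\mu^{n-r}$, and
$$e\le\omega(X),\qquad \mu\le\omega(X),\qquad \deg X\le\omega(X)^n.\tag{1}$$
So congruences of bounded weight on $V$ form finitely many families. If $V=\mathbf P^n$ and $a=1$, the ratio of two general sections of $H$ is a first integral of degree at most $\mu$.

The following setting is used in sections 1 and 2. Let $P$ be a desingularization of $\mathcal U$, with maps $\pi:P\to X$ and $g:P\to V$. We keep the letters $H,h$ for the pullbacks to $P$, and to any variety mapping to $P$. Let
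$$f:P\to\mathbf P^n$$
be the composition of $g$ with a general linear projection; if $V=\mathbf P^n$, take $f=g$. It has degree $\alpha=ad$, and it is birational on the general fibre of $\pi$. Let $U\subset\mathbf P^n$ be a dense open set over which $f$ is finite and étale. Let $R_\pi\subset P\times P$ be the closure of the set of pairs in the same general fibre of $\pi$.

By a *curve $C$* we mean the intersection of a general fibre of $\pi$ with the preimages of $r-1$ general hyperplanes of $\mathbf P^n$. It is smooth and irreducible, it maps birationally onto $f(C)$, and
$$H\cdot C=0,\qquad h\cdot C=e,\qquad \deg N_{C/P}=(r-1)e\ge0.$$
These curves form an irreducible family, and the union of the sets $C\times C$ is dense in $R_\pi$. Let $S$ be the closure of the set of curves $f(C)$ in the Chow variety of curves of degree $e$ in $\mathbf P^n$. For lines in $\mathbf P^n$ we have $S=X$.

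A *system* is an irreducible closed subvariety $W$ of this Chow variety containing $S$. Its general member $C_w$ is integral. The *lifts* of $C_w$ are the closures in $P$ of the components of $f^{-1}(C_w\cap U)$.

Over a suitable dense open set $W^\circ\subset W$, the lifts form finitely many irreducible families $\mathcal F$, one for each component of
$$\{(w,x)\in W^\circ\times P: f(x)\in C_w\cap U\}.$$
Each family covers $P$, and its members $C'$ have constant degrees $H\cdot C'$ and $h\cdot C'\le\alpha e$. We write:

- $\lambda(\mathcal F)=(H\cdot C')/(h\cdot C')$, the *slope* of $\mathcal F$;
- $E(\mathcal F)=$ the closure in $P\times P$ of the set of pairs on the same member of $\mathcal F$.

The variety $E(\mathcal F)$ is irreducible. We call $\mathcal F$ *adapted* if $E(\mathcal F)\supset R_\pi$.

## §1. Complexes containing a congruence.

A complex of degree $t$ is a section of $G(1,n)$ by a hypersurface of degree $t$ of the Plücker space, not containing $G(1,n)$.

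**Theorem 1.** *There is a constant $c(n)$ such that every congruence of lines of order $a$ in $\mathbf P^n$ lies in a complex of degree at most $c(n)\,a$.*

We prove the two necessary lemmas in the general setting of §0.

**Lemma 2.** *Let $W$ be a system, and suppose that all its adapted families of lifts have slope at least $\lambda_0>0$. There is a dense open set $S^\circ\subset S$ such that every irreducible closed curve $\Gamma\subset W$ meeting $W^\circ$ satisfies*
$$\#(\Gamma\cap S^\circ)\le\frac{4(n-1)\mu}{\lambda_0}\,\deg\Gamma .$$

*Proof:* Choose $S^\circ$ so that each of its points is $f(C)$ for a curve $C$ which meets $f^{-1}(U)$ and satisfies $C\times C\not\subset E(\mathcal F)$ for every non-adapted $\mathcal F$. Replace $\Gamma$ by its normalization, and mark finitely many points $s\in\Gamma$ lying over $S^\circ$. For each of them fix such a curve $C$. We have to bound the number of marked points.

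*1) The surfaces.* Let $\Sigma\subset\Gamma\times\mathbf P^n$ be the irreducible surface swept out by the curves of $\Gamma$. The part of $\Sigma$ over $U$ has a finite étale preimage in $\Gamma\times P$. For each component of this preimage, let $T$ be a desingularization of its closure, and let $q:T\to P$ be the projection.

The components of the general fibre of $T\to\Gamma$ are lifts from a single family $\mathcal F$. We call its slope the slope of $T$.

For each marked point $s$, the curve $\{s\}\times C$ lies in the image of some $T$. We assign $s$ to one such $T$. Then $C$ is the image of a component of a fibre of the Stein factorization of $T\to\Gamma$. Such a fibre is a limit of members of $\mathcal F$, so $C\times C\subset E(\mathcal F)$. Therefore $\mathcal F$ is adapted, and $T$ has slope at least $\lambda_0$.

We also have
$$\sum_T (H\cdot h)_T\le\mu\deg\Gamma.\tag{2}$$
Indeed, take a general hyperplane $\Pi\subset\mathbf P^n$ and a general $H_0\in|H|$. The left side counts the points of the surfaces $T$ lying over both $\Pi$ and $H_0$. These give distinct points of $\Gamma\times f^{-1}(U)$.

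The curve $\gamma=\Sigma\cap(\Gamma\times\Pi)$ has degree $\deg\Gamma$ with respect to $\mathcal O_{\mathbf P^n}(1)$, by the definition of Chow coordinates. It does not map into the hypersurface $f_*H_0$, which has degree $\mu$. Over a point of $\gamma$ with image $y\in U$, at most $\operatorname{mult}_y f_*H_0$ points are counted. This proves (2).

*2) The foci.* Fix a marked point $s$ assigned to $T$, and let $\varepsilon$ be a local parameter of $\Gamma$ at $s$.

The cone over a curve $C_w$ with a fixed vertex of dimension $n-3$ is given by a form $G(w;y)$ of degree $e$ in $y$, linear in the Chow coordinates of $w$. Take $n-1$ general vertices, and let $G_1,\dots,G_{n-1}$ be the resulting equations of $f(C)$, pulled back to $P$. Their differentials are independent at the general point of $C$. Since $G(w;y)$ vanishes on $\Sigma$, the pullbacks of the $G_l$ to $T$ are divisible by $\varepsilon$.

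The differentials of the $G_l$ define a generically bijective map
$$\mathcal O_C(-eh)^{n-1}\longrightarrow \mathcal I_C/\mathcal I_C^2 .$$
Let $\Delta$ be the divisor of its determinant. For lines, this is the divisor of foci. In general,
$$\deg\Delta=(n-1)e^2-\deg N_{C/P}\le(n-1)e^2.$$

Let $\mathcal J\supset\mathcal I_C$ be the ideal of $\Delta$ in $P$. By Cramer's rule, $\mathcal J\mathcal I_C\subset\mathcal I_C^2+(G_1,\dots,G_{n-1})$. Thus the ideals $I=\mathcal I_C\mathcal O_T$ and $J=\mathcal J\mathcal O_T$ satisfy, near the fibre $T_s$,
$$I\subset J,\qquad IJ\subset I^2+(\varepsilon).\tag{3}$$

*3) A vertical divisor.* We claim that, after blowing up $T$, there are an effective divisor $Z_s$ supported on $T_s$ and an integer $m_s\ge1$ with
$$q_*Z_s=m_sC,\qquad Z_s^2=-2m_s\deg\Delta.\tag{4}$$

We may assume that $I$, $J$, $I^2+(\varepsilon)$ and $J^2+(\varepsilon)$ are invertible. The last two ideals define divisors $A_1\ge A_2$ supported on $T_s$. Put $Z_s=A_1-A_2$.

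Let $z$ be a point of the support of $Z_s$, with maximal ideal $\mathfrak m$, and let $i,j$ be generators of $I,J$ at $z$. We have $(i^2,\varepsilon)\ne(j^2,\varepsilon)$. So the principal ideal $(j^2,\varepsilon)$ is not generated by $\varepsilon$, and hence is generated by $j^2$. For the same reason $i\in\mathfrak m j$. Then (3) gives $ij\in\mathfrak m\,ij+(\varepsilon)$. It follows that $ij\in(\varepsilon)$, and so $i^2\in(\varepsilon)$.

Consequently, in a neighbourhood of its support,
$$Z_s=T_s-2B,$$
where $B$ is the divisor defined by $J$.

Since $i\in\mathfrak m$, the support of $Z_s$ maps into $C$. It contains every component of $T_s$ that dominates $C$, because $J$ is the unit ideal at the general point of such a component. This gives the first equality in (4), with $m_s\ge1$.

Let $K$ be a component of $Z_s$. The surjection $q^*\mathcal J|_K\to\mathcal O_K(-B)$ kills the image of $\mathcal I_C$, since $i\in\mathfrak m j$ at every point of $K$. It therefore factors through the pullback of the line bundle $\mathcal J/\mathcal I_C=\mathcal O_C(-\Delta)$. A surjection of line bundles is an isomorphism, so
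$$B\cdot K=\deg(K\to C)\deg\Delta .$$
As $T_s\cdot K=0$, the second equality in (4) follows.

*4) The index inequality.* Suppose that $\nu>0$ marked points are assigned to $T$, and let $\lambda\ge\lambda_0$ be its slope. Put
$$D=H-\lambda h-x\sum_s Z_s,\qquad x=\frac{\lambda}{2(n-1)e}.$$
The class $D$ is orthogonal to the fibres of $T\to\Gamma$, so $D^2\le0$ by the Hodge index theorem. The $Z_s$ are disjoint, and $H$ and $h$ are nef. Using (4) we get
$$0\ \ge\ -2\lambda(H\cdot h)_T+\sum_s m_s\bigl(2x\lambda e-2x^2(n-1)e^2\bigr)\ \ge\ -2\lambda(H\cdot h)_T+\frac{\nu\lambda^2}{2(n-1)}.$$
Thus $\nu\le4(n-1)(H\cdot h)_T/\lambda_0$. Summing over $T$ and using (2) proves the lemma. ∎

**Lemma 3.** *Let $W\ne S$ be a system of dimension $m$, and let $M\ge1$. Suppose that, for some dense open set $S^\circ\subset S$, every irreducible closed curve $\Gamma\subset W$ meeting $W^\circ$ has at most $M\deg\Gamma$ points in $S^\circ$. Then some hypersurface of degree at most $3^m\,m!\,M\deg W$ contains $S$ and not $W$.*

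*Proof:* Note that $m\ge2$, since $\dim S\ge1$. Let $p:W\to\mathbf P^m$ be a finite linear projection. Suppose that $p(S)$ lies on no hypersurface of degree $t\ge1$, and put
$$\nu=\binom{t+m}{m}-1\ge \frac{t^m}{m!}.$$
We can choose $\nu$ points of $p(S^\circ)$, and a further point $x_0\notin p(W\setminus W^\circ)$, so that the $\nu+1$ points impose independent conditions on forms of degree $t$.

The ideal of these points is $(t+1)$-regular. Hence the forms of degree $t+2$ through them define a birational morphism on the blow-up of the points. By Bertini's theorem, $m-1$ general such forms cut out an irreducible curve through all the points.

The preimage of this curve in $W$ has pure dimension one and degree at most $(t+2)^{m-1}\deg W$. Each of its components has a point over $x_0$, and so meets $W^\circ$. Together the components contain at least $\nu$ points of $S^\circ$. Therefore
$$t^m/m!\le M(3t)^{m-1}\deg W,$$
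that is, $t\le3^{m-1}m!\,M\deg W$. For the first integer $t$ beyond this bound, $p(S)$ lies on a hypersurface of degree $t$. The cone over it has the required properties. ∎

*Proof of Theorem 1:* Take $W=G(1,n)$. By Bertini's theorem, the preimage in $P$ of a general line is irreducible. There is therefore a single family of lifts, of slope $\mu/a$. By Lemma 2 we can apply Lemma 3 with $M=4(n-1)a$. ∎

## §2. Congruences of given order.

This section is devoted to the main result.

**Theorem 4.** *For all $n$ and $e$ there are constants $c$ and $k$ with the following property. Let $X$ be a congruence of order $a$, with members of degree at most $e$, on a variety $V$ of dimension $n$ and degree $d$. Then $X$ is composed with a congruence $Y$ on $V$, of order at most $a$, such that*
$$\omega(Y)\le c\,(ad)^k .$$

*If $X$ is a congruence of lines in $\mathbf P^n$, then moreover one of the following holds:*

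*(i) $\deg X\le c\,a^k$;*

*(ii) the general member of $Y$ contains infinitely many lines through its general point, and in particular has dimension at least two.*

The bound does not involve the degree of $X$. By (1), it bounds both the degree of $Y$ and the degree of its members. For $n=3$, the members of $Y$ in case (ii) are planes.

The proof needs two more lemmas. Below, $c$ and $k$ denote constants depending only on $n$ and $e$, which may change from one occurrence to the next.

Let $\mathcal F$ be a family of lifts of a system $W$, and put $E=E(\mathcal F)$. For $R\subset P\times P$ we write $R(x)=\{y:(x,y)\in R\}$.

Suppose $R$ is irreducible and dominates both factors. By generic flatness, a component of $R\times_PE$ that dominates the middle factor has dimension $\dim R+\dim E-n$ and dominates both $R$ and $E$. We call its image under $(x,y,z)\mapsto(x,z)$ a *prolongation* of $R$. For general $y$, every component of $E(y)$ contains $y$. Hence every prolongation of $R$ contains $R$.

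Starting from $R_1=E$, take successive prolongations
$$R_1\subsetneq R_2\subsetneq\dots\subsetneq R_l=R,$$
until no prolongation is strictly larger. Since $\dim E\ge n+1$, we have $l\le n$. Fix one such sequence for each family, and call $\mathcal F$ *connecting* if $R=P\times P$.

The next lemma is Campana's quotient construction [C] (see also [Ko], IV.4), together with a degree estimate.

**Lemma 5.** *If $\mathcal F$ is not connecting, there is a nonconstant rational fibration of $P$, with irreducible general fibre, such that $R(y)$ is the closure of the fibre through a general point $y$. Moreover,*
$$\deg (f\times f)(R)\le(c\deg W)^n .$$

*Proof:* Let $(x,y)$ be a general point of $R$, and let $F$ be the unique component of $R(x)$ containing $y$. All prolongations of $R$ equal $R$, so $E(y)\subset R(x)$. Each component of $E(y)$ contains $y$, so $E(y)\subset F$.

Let $P^\circ$ be a dense open set over which the first projection of $E$ is flat. The inclusion $E(y')\subset F$ holds for general $y'\in F$, and therefore, by flatness, for every $y'\in F\cap P^\circ$. A general point of any component of $R_{j+1}(y)$ lies in $E(y')$ for some $y'\in R_j(y)\cap P^\circ$. By induction, $R_j(y)\subset F$ for all $j\le l$.

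Comparing dimensions gives $R(y)=F$. Thus $R(y)$ is irreducible, contains $y$, and does not change when $y$ moves in a dense open subset of it. The rational map $y\mapsto R(y)$ to the Chow variety of $P$ is the required fibration.

For the estimate, denote images under $f\times f$ by a prime. The set
$$\{(w,x,y)\in W\times\mathbf P^n\times\mathbf P^n: x,y\in C_w\}$$
is the intersection of $W\times\mathbf P^n\times\mathbf P^n$ with a closed set depending only on $n$ and $e$. The variety $E'$ is the projection of one of its components. Hence $\deg E'\le c\deg W$.

Consider the component of $R_j\times_PE$ defining $R_{j+1}$. Its image in $R'_j\times_{\mathbf P^n}E'$ has dimension $\dim R'_j+\dim E'-n$ and dominates the middle factor. It is therefore a component of
$$(R'_j\times\mathbf P^n)\cap(\mathbf P^n\times E').$$
By Bézout's inequality, $\deg R'_{j+1}\le c\deg R'_j\deg E'$. Since $l\le n$, the estimate follows. ∎

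The proof of the next lemma is the differentiation argument used by Nadel [N] and by Ein, Küchle and Lazarsfeld [E-K-L]; compare also [H-K]. We apply it to a combination of $H$ and $h$, which gives a bound independent of $W$.

**Lemma 6.** *If $\mathcal F$ is connecting, then*
$$\lambda(\mathcal F)\ge\frac{n\mu}{(2n\alpha e)^n}.$$

*Proof:* Let $L$ be a nef line bundle on $P$, of degree $\delta$ on the members of $\mathcal F$. Let $A_m(x)\subset H^0(P,L)$ be the space of sections of multiplicity at least $m$ at $x$. We claim that
$$A_{m+\delta}(x)\subset A_m(y)\quad\text{for } m\ge1 \text{ and general }(x,y)\in E.\tag{5}$$

For $m=1$ this holds because a section of multiplicity $\delta+1$ at $x$ vanishes on every member of $\mathcal F$ through $x$.

Assume (5) for $m$. Take a general $(x,y)\in E$, a section $\sigma\in A_{m+\delta+1}(x)$, and a tangent vector $v$ to $P$ at $y$. By generic smoothness there is a holomorphic arc $(x(u),y(u))$ in $E$ through $(x,y)$ with $y'(0)=v$. Near the general point $x$ the spaces $A_{m+\delta+1}$ form a vector bundle. So $\sigma$ extends to a holomorphic family $\sigma_u\in A_{m+\delta+1}(x(u))$. Let $\dot\sigma$ be its derivative at $u=0$.

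Work in local coordinates and trivializations. Differentiating the identities $(\partial^\beta\sigma_u)(x(u))=0$, for $|\beta|<m+\delta$, gives $\dot\sigma\in A_{m+\delta}(x)$. By induction,
$$\dot\sigma\in A_m(y),\qquad \sigma_u\in A_m(y(u)).$$
Now differentiating $(\partial^\beta\sigma_u)(y(u))=0$, for $|\beta|=m-1$, gives $\partial_v\partial^\beta\sigma(y)=0$. Since $v$ is arbitrary, $\sigma\in A_{m+1}(y)$. This proves (5).

Applying (5) along the prolongations, we get $A_{l\delta+1}(x)\subset A_1(y)$ for general $(x,y)\in R=P\times P$. Hence $A_{n\delta+1}(x)=0$ for general $x$. The same argument applies to every power of $L$, so
$$h^0(P,L^{t})\le\binom{n\delta t+n}{n}.$$
As $L$ is nef, asymptotic Riemann–Roch gives $L^n\le(n\delta)^n$.

Let $e_1$ and $e_2$ be the degrees of $h$ and $H$ on the members of $\mathcal F$. We have $e_2>0$, since otherwise $\pi$ would contract the members and $\mathcal F$ would not be connecting. Take $L=e_1H+e_2h$, so that $\delta=2e_1e_2$. Then
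$$n\,e_1e_2^{\,n-1}\mu\le L^n\le(2n\,e_1e_2)^n .$$
This says that $n\mu\le(2ne_1)^n\lambda(\mathcal F)$, and $e_1\le\alpha e$. ∎

*Proof of Theorem 4:* We may assume that the members have degree exactly $e$. We first find a system of degree at most $c\alpha^k$ with an adapted family of lifts that is not connecting.

Start with a component $W$ of the Chow variety containing $S$. Its dimension and degree are bounded in terms of $n$ and $e$.

Suppose that every adapted family of the current system $W$ is connecting. Then $W\ne S$, because for $W=S$ the curves $C$ themselves form an adapted family that is not connecting. By Lemmas 6 and 2, the hypothesis of Lemma 3 holds with
$$M=4(2n\alpha e)^n .$$
So a hypersurface of degree at most $c\alpha^n\deg W$ contains $S$ and not $W$. Replace $W$ by a component of the intersection that contains $S$. The dimension drops by one, and the new degree is at most $c\alpha^n(\deg W)^2$.

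The number of steps is bounded in terms of $n$ and $e$. When the process stops, we have a system $W$ with $\deg W\le c\alpha^k$ and an adapted family $\mathcal F$ that is not connecting.

Apply Lemma 5 to $\mathcal F$, and let $F$ denote the closure of a general fibre of the resulting fibration. Since $R\supset E(\mathcal F)\supset R_\pi$, the general fibre of $\pi$ lies in one of these fibres. In particular $0<\dim F<n$.

The varieties $g(F)$ therefore form a congruence $Y$ on $V$, and $X$ is composed with $Y$. The order of $Y$ is at most $\deg g=a$. Finally, $R(Y)=(g\times g)(R)$. Writing $h_1,h_2$ for the two pullbacks of $h$, we obtain
$$\omega(Y)\le(h_1+h_2)^{\dim R}\cdot R\le\alpha^2\deg(f\times f)(R)\le c\alpha^k .$$

Now let $X$ be a congruence of lines in $\mathbf P^n$. If the final system is $W=S=X$, then (i) holds. Otherwise $\dim W\ge n$. Then infinitely many members of $\mathcal F$ pass through a general point of $P$, and they all lie in the fibre $F$ through that point. Their images are infinitely many lines in $g(F)$, which gives (ii). ∎

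## §3. Construction of the congruences of order one.

A congruence of order one on $V$ is the same thing as a rational fibration of $V$ with irreducible general fibre. In this case Theorem 4 can be iterated on the fibres.

**Theorem 7.** *There is a constant $c(n,e)$ with the following property. Every congruence $X$ of order one in $\mathbf P^n$, with members of degree at most $e$, fits in a tower of dominant rational maps*
$$\mathbf P^n\dashrightarrow X=B_s\dashrightarrow B_{s-1}\dashrightarrow\cdots\dashrightarrow B_0=\mathrm{point},\qquad \dim B_i>\dim B_{i-1},$$
*such that:*

*(i) the general fibre $V_i$ of $\mathbf P^n\dashrightarrow B_i$ is irreducible;*

*(ii) the fibres $V_i$ contained in a general $V_{i-1}$ form on it a congruence of order one and weight at most $c(n,e)$.*

*In particular, $X$ has a first integral of degree at most $c(n,e)$.*

*Proof:* Suppose that $B_i$ has been constructed and $\dim B_i<\dim X$. By (1), $\deg V_i$ is bounded in terms of $n$ and $e$. Let $K=\mathbf C(B_i)$, and let $V$ be the closure in $\mathbf P^n_{\overline K}$ of the geometric generic fibre over $B_i$. The members of $X$ give a congruence of order one on $V$.

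The field $\overline K$ is abstractly isomorphic to $\mathbf C$. So Theorem 4 gives a fibration of $V$, of bounded weight, that is constant on these members.

This fibration need not be defined over $K$. However, its Galois conjugates have the same weight and are also constant on the members. Let $\Lambda$ be the algebraic closure in $\overline K(V)$ of the compositum of the function fields of their bases. The field $\Lambda$ is Galois stable, so it descends to a field between $K$ and $\mathbf C(X)$, algebraically closed in $\mathbf C(\mathbf P^n)$. This field defines $B_{i+1}$.

At most $n$ of the conjugates already generate a field with the transcendence degree of $\Lambda$. The relation of the fibration defined by $\Lambda$ is a component of the intersection of their relations. By Bézout's inequality its degree is bounded in terms of $n$ and $e$.

After at most $n-1$ steps we reach $X$. The last assertion follows from (1), applied to $\mathbf P^n\dashrightarrow B_1$. ∎

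The theorem gives a construction of all congruences of order one. The subvarieties of $\mathbf P^n\times\mathbf P^n$ of degree at most $c(n,e)$ are parametrized by a fixed space $\mathcal R$ of finite type. The $i$-th step of the tower is determined by a rational map
$$B_{i-1}\dashrightarrow\mathcal R,$$
which assigns to a general point the relation of a congruence of order one on the corresponding fibre. Conversely, any succession of such maps defines a congruence of order one in $\mathbf P^n$. The only unbounded data are the degrees of these maps.

**Congruences with a fundamental curve.** Let $n\ge3$, and let $B_1$ be the pencil of hyperplanes through a linear space of codimension two. Take a smooth rational curve of degree $m$ meeting that space in $m-1$ points, and in each hyperplane take the lines through the residual point of the curve. This is a tower with two steps, and its degree grows with $m$. For $m=2$ it is the smooth scroll of bidegree $(1,2)$ of [A-B-T]. For $m\ge3$ it is singular, by Theorem 2 of that paper.

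**Congruences on a pencil of quadrics.** The first step need not be linear. Let $Q_t$ be a general pencil of quadrics in $\mathbf P^4$, and choose a line $L_t\subset Q_t$ depending rationally on $t$. The lines of $Q_t$ meeting $L_t$ form a congruence of order one on $Q_t$, and together they form one in $\mathbf P^4$.

We end with two consequences of the existence of a bounded first integral.

**Corollary 8.** *All the lines of a congruence of lines of order one in $\mathbf P^n$ meet an irreducible subvariety of codimension two and degree at most $c(n,1)^2$.*

*Proof:* Let $A/B$ be a first integral, with $A,B$ coprime forms of degree at most $c(n,1)$. On a general line of the congruence $A$ and $B$ are proportional, so the line meets $\{A=B=0\}$. Since the congruence is irreducible, one component of this set meets all its lines. ∎

**Corollary 9.** *Let $n\ge2$, and let $\partial$ be a derivation of $\mathbf C[x_1,\dots,x_n]$ with $\partial^{e+1}x_i=0$ for all $i$. Then $\partial$ kills a nonconstant polynomial of degree at most $c(n,e)$, whatever the degrees of its coefficients.*

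*Proof:* We may assume $\partial\ne0$. The derivation is locally nilpotent, and the orbits of $\exp(t\partial)$ have degree at most $e$. The closures of the general orbits form a congruence of order one in $\mathbf P^n$.

By Theorem 7 there are coprime polynomials $A,B$ of degree at most $c(n,e)$, not both constant, with $B\,\partial A=A\,\partial B$. Then $A$ divides $\partial A$ and $B$ divides $\partial B$. For a locally nilpotent derivation of a domain in characteristic zero, this forces $\partial A=\partial B=0$ ([Fr], Chapter 1). ∎

The case $e=1$ is that of the quasi-translations, which go back to Gordan and Noether. These need not have a linear invariant, as de Bondt showed in [B]. By Corollary 9, they always have an invariant of degree at most $c(n,1)$.
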